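\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Tr}{tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\KL}{KL}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[A universal position of convex bodies]{A universal position of convex bodies and the radius of the Banach--Mazur compactum}
\author{Claude}
\date{Autonomous unpublished manuscript}

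\begin{abstract}
By John's theorem, every convex body in $\R^n$ is within Banach--Mazur distance $n$ of the Euclidean ball. We determine, up to a factor $(\log\log n)^2$, how much can be gained by replacing the ball with another reference body. First, we show that every convex body is at distance at least $cn/\log n$ from some other convex body, which answers a question of Bizeul and Klartag in the negative. We then prove our main result: there is a single convex body which is within distance $Cn(\log\log n)^2/\log n$ of all convex bodies in $\R^n$. The body is obtained from a new position, in which each convex body is covered by a homothet of any other with this ratio.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the role of the Euclidean ball in John's theorem. Let $\cK^n$ be the set of convex bodies in $\R^n$, with no symmetry assumed. The Banach--Mazur distance $d(K,L)$ is the least $\lambda\ge1$ such that some affine image of $K$ contains $L$ and is contained in a translate of $\lambda L$. John \cite{J} proved, using the ellipsoid of maximal volume, that $d(K,B_2^n)\le n$ for every $K\in\cK^n$, and that $d(K,B_2^n)\le\sqrt n$ if $K$ is centrally symmetric.

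Much work has gone into replacing the ball by a general body. Gordon, Litvak, Meyer and Pajor \cite{GLMP} showed that if $L$ is in a position of maximal volume in $K$, then $L\subset K\subset -nL$ for a suitable choice of origin. Artstein-Avidan and Putterman \cite{AP} found that their saddle-John position gives the same inclusions. These results produce John's ratio $n$ for every reference body. It is natural to ask whether a well-chosen reference body does better.

\begin{definition}
The \emph{radius of the Banach--Mazur compactum} is
\[
\rad_n=\inf_{K_0\in\cK^n}\ \sup_{K\in\cK^n} d(K_0,K).
\]
\end{definition}

Within the class of symmetric bodies the corresponding question was settled by Gluskin \cite{Gl}: the diameter has order $n$, so the radius has order $\sqrt n$, and the ball is an optimal center up to a constant. For general bodies, Rudelson \cite{R2} bounded the diameter by $n^{4/3}$ times a power of $\log n$. Bizeul and Klartag \cite{BK} recently reduced this to $n$ times a power of $\log n$ (see also \cite{Bi}), and asked whether, in analogy with the symmetric case, $\rad_n\le C\sqrt n\log^\alpha n$. To our knowledge, the only asymptotic bounds on record are the immediate ones, $\sqrt n\le\rad_n\le n$. No symmetric $K_0$ improves the upper bound, since its distance to the simplex is $n$. We refer to the survey of Lassak and Szarek \cite{LS} for the history, and for what is known in the plane.

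We show that neither of the two immediate bounds has the right order.

\begin{theorem}\label{thm:radius}
There are absolute constants $c,C>0$ such that for all $n\ge3$,
\[
c\,\frac{n}{\log n}\ \le\ \rad_n\ \le\ C\,\frac{n\,(\log\log n)^2}{\log n}.
\]
\end{theorem}

Thus the compactum has no approximate center in the sense of Bizeul and Klartag, and yet John's bound can be improved by an unbounded factor.

The lower bound is elementary, and combines a counting argument with a net of operators, in the manner of \cite{Gl}. The closest earlier results we know concern approximation by polytopes with $N$ vertices, where ratios of order $n/\log N$ appear in an upper bound of Nasz\'odi \cite{N} and in a lower bound of Huang and Rudelson \cite{HR}. There the approximating polytope depends on the body, whereas we must serve all bodies at once.

The upper bound is our main result. We derive it from the existence of a position which, unlike those of \cite{GLMP,AP}, is chosen for each body separately and then works for every pair.

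\begin{theorem}\label{thm:position}
Let $n\ge3$ and $\lambda_n=Cn(\log\log n)^2/\log n$. One may assign to every $K\in\cK^n$ an invertible affine image $\widetilde K$ and a point $z_K\in\widetilde K$ in such a way that
\[
\widetilde K\subset\lambda_n(\widetilde L-z_L)\qquad\text{for all }K,L\in\cK^n.
\]
\end{theorem}

We call $\widetilde K$ a \emph{universal position} of $K$. If $K_0$ is the closed convex hull of all the bodies $\widetilde K$, then $\widetilde L\subset K_0\subset\lambda_n(\widetilde L-z_L)$ for every $L$, which is the upper bound in Theorem \ref{thm:radius}.

Let us outline the construction. We describe the points of $K$ by the values of about $n\log n$ affine functions, which form an approximate decomposition of the identity. Each of these coordinates receives $R\approx\log n/\log\log n$ labels, recording the geometry of $K$ in larger and larger neighborhoods of the coordinate. The total number of labels, over all bodies, is so small that they can be represented by almost orthogonal random vectors in $\R^n$. We position $K$ by sending each coordinate to the normalized sum of the vectors of its labels. Two bodies then interact only through their common labels. The main task is to show that few of the $R$ levels of labels can contribute much to a violation of the inclusion. For this we use a Poisson process of nonnegative affine functions whose sum has maximal entropy.

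Several ingredients are adapted from elsewhere. Random sparsification of a John decomposition is due to Rudelson \cite{R1}. The optimality condition for our entropy problem is modelled on the characterization of capacity-achieving inputs \cite[Theorem 4.5.1]{Ga}. The nested labels are a weighted form of color refinement \cite{WL}, and averaging over their radius is the region-growing idea of \cite{LR}. The use of Vapnik--Chervonenkis theory for coarse approximation appears in \cite{N}.

\subsection*{Organization}
Section \ref{sec:prelim} fixes notation and lists the standard results we need. In Section \ref{sec:lower} we prove the lower bound. In Section \ref{sec:decomp} we attach to a convex body its Poisson processes and its coordinates. In Section \ref{sec:labels} we define the labels and prove the key inequality comparing two bodies. In Section \ref{sec:position} we realize the labels in $\R^n$, prove Theorem \ref{thm:position}, and comment on the remaining gap.

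\section{Preliminaries and some probability}\label{sec:prelim}

\subsection{Notation and basic facts}
The letters $c,C$ denote positive absolute constants, whose values may vary. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_1$ for the $\ell_1$-norm, $\|\cdot\|$ for the operator norm, and $t_-=\max(-t,0)$. The total mass of a measure $p$ is $|p|$. By John's theorem, we may and shall assume that $n$ exceeds a large absolute constant.

If $K$ is in John position, then $B_2^n\subset K\subset nB_2^n$. In both the John and the L\"owner positions there are at most $n^2$ points $u_j\in\partial K\cap S^{n-1}$ and weights $c_j>0$ with
\begin{equation}\label{eq:john}
\sum c_ju_j=0,\qquad\sum c_j\,u_j\otimes u_j=I_n,\qquad\sum c_j=n.
\end{equation}

Put $d=n+1$. Let $\cA$ be the $d$-dimensional space of affine functions on $\R^n$, and let $\cA_K$ be the cone of those which are nonnegative on $K$. Set $\nu(f)=d\,f(0)$. If $K$ is in John position and $f\in\cA_K$, then
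\begin{equation}\label{eq:mass}
|\nabla f|\le\nu(f)/d,\qquad 0\le f\le\nu(f)\ \text{ on }K.
\end{equation}

From Section \ref{sec:decomp} on we use the parameters
\[
\Lambda=(\log n)^{12},\qquad R=\Big\lfloor\frac{\log n}{100\log\Lambda}\Big\rfloor,\qquad\delta=n^{-1/20},\qquad\eta=R^{-2},
\]
and we let $\cT=\{1,2,4,\ldots\}\cap[1,R]$. Note that $\Lambda^R\le n^{1/100}$ and $e^R=n^{o(1)}$.

\subsection{Some probabilistic facts}
All the facts below are standard.

\smallskip\noindent(F1) If $(f_b)$ is a Poisson process with finite intensity measure $p$ and $\varphi$ is bounded, then $\sum_b\varphi(f_b)$ has mean $\int\varphi\,dp$ and variance $\int\varphi^2dp$, and
\[
\log\E\exp\sum_b\varphi(f_b)=\int(e^\varphi-1)\,dp.
\]

\noindent(F2) We write $h$ for differential entropy and $\KL(X\|Y)$ for the relative entropy of the laws of $X$ and $Y$. Relative entropy is lower semicontinuous under weak convergence. If $\PP(X\in E)\ge\frac12$, then
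\[
\KL(X\|Y)\ge\tfrac12\log\frac1{\PP(Y\in E)}-\log2.
\]

\noindent(F3) If $X_i$ are independent positive semidefinite $n\times n$ matrices with $\|X_i\|\le w$ and $\sum\E X_i=I_n$, then $\sum X_i\ge\frac12I_n$ with probability at least $1-ne^{-c/w}$ \cite{T}.

\smallskip\noindent(F4) Suppose a class of sets cuts at most $\Pi$ subsets out of any $k$ points. Then, with probability at least $1-8\Pi e^{-k\gamma^2/32}$, the empirical measure of $k$ independent samples is within $\gamma$ of the true measure on every set of the class \cite[Theorem 12.5]{DGL}. For half-spaces in $\R^s$ one may take $\Pi=(k+1)^{s+1}$.

\smallskip\noindent(F5) Let $O\in O_n$ be Haar distributed, let $\Delta$ be a symmetric matrix, and let $z,z'\in B_2^n$. By concentration on the sphere and polarization, each of the inequalities
\[
|\langle Oz,z'\rangle|\le n^{-1/4},\qquad\Big|\langle\Delta Oz,Oz'\rangle-\frac{\Tr\Delta}n\langle z,z'\rangle\Big|\le\|\Delta\|\,n^{-1/4}
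\]
fails with probability at most $Ce^{-c\sqrt n}$.

\smallskip\noindent(F6) Let $\Gamma$ be an $n\times n$ matrix with independent $N(0,1/n)$ entries. The events that $\|\Gamma\|>3$, or that a given column has norm greater than $2$, have probability at most $e^{-n/2}$. If $\Gamma_0$ is obtained by deleting $k\ge2$ columns, then the formula for the mean of the inverse Wishart distribution gives $\E\Tr(\Gamma_0^T\Gamma_0)^{-1}=n(n-k)/(k-1)$.

\section{The lower bound}\label{sec:lower}

We construct so many bodies, no two of which cover each other cheaply, that two of them must approximate $K_0$ in almost the same position.

Let $k=\lceil C\log n\rceil$. Choosing points at random, we find a set $\Theta\subset S^{k-1}$ of $n^3$ points with pairwise inner products at most $\frac12$. For $H\subset\Theta$ let $L_H=\conv(\frac12B_2^k\cup H)$. Write $d=m(k+1)+q$ with $0\le q\le k$, and denote the points of $\R^d$ by $((s_j,v_j)_{j\le m},t)$, where $s_j\in\R$, $v_j\in\R^k$ and $t\in\R^q$. Define
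\[
K_H=\Big\{s_j\ge0,\ \ v_j\in s_jL_H,\ \ t_l\ge0,\ \ \sum s_j+\sum t_l=1\Big\}.
\]
This is an $n$-dimensional convex body in a fixed hyperplane, and its diameter is at most $3$. It contains a ball of radius $1/(3d)$ around the point $p$ at which all $v_j$ vanish and all $s_j,t_l$ are equal.

\begin{lemma}\label{lem:separated}
If $H\not\subset H'$ and $K_H+a\subset\lambda K_{H'}$ for some $a\in\R^d$ and $\lambda>0$, then $\lambda\ge m/3$.
\end{lemma}

\begin{proof}
Take $\theta\in H\setminus H'$ and let $f_j=\frac12s_j-\langle\theta,v_j\rangle$. On $\lambda K_{H'}$ we have $0\le f_j\le\frac32s_j$. The point of $K_H$ with $s_j=1$ and $v_j=\theta$ has $f_j=-\frac12$, so $f_j(a)\ge\frac12$ for each $j$. Since $f_j(p)\ge0$ and $p+a\in\lambda K_{H'}$, we get $\frac m2\le\sum_jf_j(p+a)\le\frac32\lambda$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:radius}]
Let $B_2^n\subset K_0\subset nB_2^n$, and suppose $d(K_0,K_H)\le D\le n$ for every $H$. There are linear maps $A_H$ such that, up to translations, $K_H\subset A_HK_0\subset DK_H$. It follows that $\|A_H\|\le2n$ and $\|A_H^{-1}\|\le6n^2$.

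The ball of radius $2n$ in the operator norm is covered by $(1+48n^4)^{n^2}$ sets of diameter $1/(6n^3)$, and this number is smaller than $2^{n^3}$. Hence $\|A_H-A_{H'}\|\le1/(6n^3)$ for some $H\ne H'$, and we may assume $H\not\subset H'$. Then
\[
A_HK_0\subset A_{H'}K_0+A_{H'}B_2^n\subset2A_{H'}K_0,
\]
so $K_H$ lies in a translate of $2DK_{H'}$. By Lemma \ref{lem:separated}, $D\ge m/6\ge cn/\log n$.
\end{proof}

\section{Entropy and a decomposition of the identity}\label{sec:decomp}

Throughout this section, $K$ is in John position. With $u_j,c_j$ as in \eqref{eq:john}, let $\chi_j=(1-\langle u_j,\cdot\rangle)/d$. These functions belong to $\cA_K$, span $\cA$, and satisfy $\nu(\chi_j)=1$ and $\sum c_j\chi_j=n/d$. Let
\[
G=\frac1n\sum_j\sqrt{c_j}\,\gamma_j\chi_j,
\]
where the $\gamma_j$ are independent standard Gaussians. This small, nondegenerate noise serves only to make entropies finite.

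\subsection{Poisson sums of maximal entropy}
For a finite measure $p$ on $\cA_K$, let $S_p=G+\sum_bf_b$, where $(f_b)$ is a Poisson process of intensity $p$, independent of $G$. We look for $p$ such that $S_p$ is small on $K$, while its law is hard to distinguish from its translates by elements of $\cA_K$.

\begin{proposition}\label{prop:entropy}
For each $\tau>0$ there are a finite measure $p_\tau$ on $Y_\tau=\{f\in\cA_K:\nu(f)\le\tau\}$ and a point $\zeta_\tau\in K$ such that, writing $S_\tau=S_{p_\tau}$,
\begin{align}
\int f(x)\,dp_\tau(f)&\le2&&\text{for all }x\in K,\label{eq:mean}\\
\KL(S_\tau+f\,\|\,S_\tau)&\le d\,f(\zeta_\tau)+1&&\text{for all }f\in Y_\tau.\label{eq:shift}
\end{align}
\end{proposition}

\begin{proof}
For finite measures $p$ on the compact set $Y_\tau$, put
\[
m(p)=\max_{x\in K}\int f(x)\,dp,\qquad F(p)=h(S_p)-d\,m(p)-|p|.
\]
Comparison with a Gaussian of the same covariance shows that $h(S_p)$ grows at most logarithmically in $|p|$, so $F(p)\to-\infty$ as $|p|\to\infty$. The law of $S_p$ and its second moments depend continuously on $p$ in the weak topology. Writing $h$ in terms of the entropy relative to a fixed Gaussian, we see from (F2) that $F$ is upper semicontinuous. Let $p=p_\tau$ be a maximizer, and let $S=S_p$.

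Let $p'$ be the image of $p$ under $f\mapsto f/2$. Then $2S_{p'}$ is distributed as $S$ plus an independent copy of $\sqrt3\,G$, so $h(S_{p'})\ge h(S)-d\log2$. Since $m(p')=m(p)/2$ and $|p'|=|p|$, maximality gives $m(p)\le2\log2$. This proves \eqref{eq:mean}.

Next let $q$ be a finitely supported probability measure on $Y_\tau$, and let $P_\theta$ be the sum of the points of an independent Poisson process of intensity $\theta q$. The difference $h(S+P_\theta)-h(S)$ is the mutual information between $P_\theta$ and $S+P_\theta$. Keeping only the configurations with exactly one point, we obtain
\[
h(S+P_\theta)-h(S)\ge\theta e^{-\theta}\int\KL(S+f\,\|\,S+P_\theta)\,dq(f).
\]
By maximality, the left-hand side is at most $\theta(d\,m(q)+1)$. Divide by $\theta$, let $\theta\to0$, and use (F2):
\[
\min_{x\in K}\int\big(\KL(S+f\,\|\,S)-d\,f(x)\big)\,dq(f)\le1.
\]
The integral is affine in $x$ and in $q$. By the minimax theorem, any finitely many of the inequalities \eqref{eq:shift} have a common solution $\zeta_\tau\in K$. By compactness of $K$, so do all of them.
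\end{proof}

\subsection{Coordinates}
We now merge the measures $p_\tau$, $\tau\in\cT$, with John's decomposition, and sparsify the result. Let $N=\lceil C_1d\log d\rceil$, where $C_1$ is a large absolute constant.

\begin{lemma}\label{lem:frame}
There are $w\in[n/N,5d/N]$ and $g_1,\ldots,g_N\in\cA_K$ with $\nu(g_i)=1$ such that
\begin{equation}\label{eq:l1}
w\sum_i|\langle\nabla g_i,x\rangle|\le20\qquad\text{for all }x\in K,
\end{equation}
and such that the form $\mathcal Q(x)=w\sum_i\langle\nabla g_i,x\rangle^2$ satisfies, for all $x\in\R^n$, $f\in\cA_K$ and $\tau\in\cT$,
\begin{gather*}
\langle\nabla f,x\rangle^2\le2\nu(f)^2\mathcal Q(x),\qquad\E\langle\nabla G,x\rangle^2\le2n^{-2}\mathcal Q(x),\\
\int\langle\nabla f,x\rangle^2dp_\tau(f)\le2\tau^2\mathcal Q(x).
\end{gather*}
\end{lemma}

\begin{proof}
Let $\pi_\tau$ be the image of the measure $\nu(f)\,dp_\tau(f)$ under $f\mapsto f/\nu(f)$, and let
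\[
\pi=\sum_jc_j\delta_{\chi_j}+\sum_{\tau\in\cT}\tau^{-1}\pi_\tau,\qquad\mathcal Q_0(x)=\int\langle\nabla f,x\rangle^2d\pi(f).
\]
By \eqref{eq:mean}, $\int f(x)\,d\pi\le5$ on $K$, and $n\le|\pi|\le5d$. We have
\[
\mathcal Q_0(x)\ge\sum_jc_j\langle\nabla\chi_j,x\rangle^2=|x|^2/d^2.
\]
Together with \eqref{eq:mass} and the definition of $\pi_\tau$, this shows that the last three inequalities of the lemma hold with $\mathcal Q_0$ in place of $2\mathcal Q$.

By Carath\'eodory's theorem, we may replace $\pi$ by a measure with at most $d^2$ atoms under which $\nabla f$ has the same moments of orders $0,1,2$. Let $(\cdot,\cdot)$ be the inner product defined by $\mathcal Q_0$, and define $v_f$ by $(v_f,x)=\langle\nabla f,x\rangle$. In this inner product the vectors $v_f$ of the atoms have norm at most $1$, and $\int v_f\otimes v_f\,d\pi$ is the identity.

Sample $g_1,\ldots,g_N$ independently from $\pi/|\pi|$, and set $w=|\pi|/N$. By (F3), $\mathcal Q\ge\mathcal Q_0/2$ except with probability $ne^{-c/w}$. Let $b=w\sum v_{g_i}-\int v_f\,d\pi$. For each atom $f$, the variable $(b,v_f)$ is a sum of independent centered terms bounded by $2w$, of total variance at most $w$. By Bernstein's inequality, $|(b,v_f)|\le1$ except with probability $2e^{-c/w}$. If $C_1$ is large, some sample satisfies all these conditions. Then for $x\in K$,
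\[
(b,x)=\int(b,v_f)(v_f,x)\,d\pi\le\int|f(x)-f(0)|\,d\pi\le10.
\]
Thus $w\sum g_i(x)=\int f(x)\,d\pi+(b,x)\le15$. Since $w\sum g_i(0)\le5$ and $g_i\ge0$ on $K$, we obtain \eqref{eq:l1}.
\end{proof}

We shall also need the L\"owner position. Choose $o\in K$ and $Q\in GL_n$ so that $Q(K-o)$ is in L\"owner position, and let $v_j=Q(x_j-o)$ and $c_j'$ be the contact points and weights from \eqref{eq:john}. Then $|Qx|\le2$ on $K$, and for $f\in\cA_K$,
\begin{equation}\label{eq:lowner}
Q^{-T}\nabla f=\sum_jc_j'f(x_j)v_j\in nf(o)\conv\{v_j\}.
\end{equation}
Define an injective linear map $\Phi:\R^n\to\R^N\oplus\R^n$ by
\[
\Phi x=\Big(\big(\sqrt w\,\langle\nabla g_i,x\rangle\big)_{i\le N},\ \delta Qx\Big).
\]
By \eqref{eq:mass} and \eqref{eq:l1}, $|\Phi x|\le5$ on $K$. For $f\in\cA$, let $\hat f$ be the unique vector in the image of $\Phi$ such that $\langle\hat f,\Phi x\rangle=\langle\nabla f,x\rangle$ for all $x$. Since $|\Phi x|^2\ge\mathcal Q(x)$, Lemma \ref{lem:frame} gives, for $f\in\cA_K$ and $v\in\R^N\oplus\R^n$,
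\begin{equation}\label{eq:hat}
|\hat f|^2\le2\nu(f)^2,\quad\ \int\langle\hat f,v\rangle^2dp_\tau\le2\tau^2|v|^2,\quad\ \E\langle\hat G,v\rangle^2\le2n^{-2}|v|^2.
\end{equation}

The \emph{coordinates} of $f\in\cA$ are the numbers $y_i(f)=w^{-1/2}\langle\hat f,e_i\rangle$, $i\le N$. They depend linearly on $f$. The projection of $e_i$ onto the image of $\Phi$ is $\sqrt w\,\hat g_i$, so $y_i(f)=\langle\hat f,\hat g_i\rangle$. Hence, for $f\in\cA_K$,
\begin{equation}\label{eq:y}
\begin{gathered}
|y_i(f)|\le2\nu(f),\qquad|y(f)|^2\le2\nu(f)^2/w,\\
\int y_i^2\,dp_\tau\le4\tau^2,\qquad\E\,y_i(G)^2\le4n^{-2}.
\end{gathered}
\end{equation}
Note that $1/w\le C\log n$.

\section{Labels and the comparison of two bodies}\label{sec:labels}

For every $K$ in John position, fix once and for all the objects of Section \ref{sec:decomp}.

\subsection{Labels}
The label of a coordinate will contain two kinds of information: its values on samples of the $S_\tau$, and the labels of the coordinates it interacts with.

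Call $E\subset\R^N$ a \emph{test} if it is the set of points lying in at least half of a given list of at most $R$ closed half-spaces, each of which depends on at most $20/\delta$ coordinates. Let $k=\lceil n^{1/10}\rceil$. Tests cut at most $(Nk)^{CR/\delta}=\exp(n^{1/20+o(1)})$ subsets out of $k$ points, while $ke^{-2R}=n^{1/10-o(1)}$. Also $\E\,y_i(S_\tau)^2\le Cn^2$, by \eqref{eq:mean}, \eqref{eq:y} and (F1). So by (F4) and Chebyshev's inequality, for each $\tau\in\cT$ we can fix points $Y^{\tau,1},\ldots,Y^{\tau,k}\in[-n^2,n^2]^N$ such that
\begin{equation}\label{eq:sample}
\Big|\frac1k\#\{l:Y^{\tau,l}\in E\}-\PP\big(y(S_\tau)\in E\big)\Big|\le e^{-R}\qquad\text{for every test }E.
\end{equation}
The \emph{record} of the coordinate $i$ is the array $\sigma(i)=(\lfloor20Y_i^{\tau,l}\rfloor)_{\tau\in\cT,\,l\le k}$.

We measure the interaction of two coordinates by
\[
T_{ij}=\sum_{\tau\in\cT}\left(\int y_i^2y_j^2\,dp_\tau+\Big(\int y_iy_j\,dp_\tau\Big)^2\right).
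\]
By \eqref{eq:hat}, the positive semidefinite matrix $(\int y_iy_j\,dp_\tau)_{i,j}$ has norm at most $2\tau^2/w$. With \eqref{eq:y}, this gives $\sum_jT_{ij}\le\sum_\tau16\tau^4/w\le\Lambda$. In particular, for each $i$ and each integer $s\ge1$, at most $\Lambda^{2s}$ indices $j$ satisfy $T_{ij}\ge\Lambda^{-s}$.

\begin{definition}
For $1\le r\le R$, the \emph{label of level $r$} of the coordinate $i$ is defined recursively as
\[
\ell_r(i)=\Big(r,\ i,\ \sigma(i),\ \big\{\ell_{r-s}(j):1\le s<r,\ T_{ij}\ge\Lambda^{-s}\big\}\Big).
\]
We denote by $\cL$ the set of all labels of all bodies in John position.
\end{definition}

\begin{lemma}\label{lem:count}
$|\cL|\le\exp(n^{1/6})$.
\end{lemma}

\begin{proof}
There are fewer than $\exp(n^{1/9})-1$ possible pairs $(i,\sigma(i))$. If $e^{b_r}-1$ is the number of labels of level $r$, it follows that $b_r\le n^{1/9}+\sum_{1\le s<r}\Lambda^{2s}b_{r-s}$. By induction, $b_r\le\Lambda^{3r}n^{1/9}\le n^{3/100+1/9}$.
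\end{proof}

Now let $K,K'$ be two bodies in John position, and mark with a prime all objects attached to $K'$. A label $\ell_r(i)$ with $r\ge2$ determines $\ell_{r-1}(i)$ by a rule which does not depend on the body: in its last entry, discard the members of level $1$ and lower the level of the others. Hence there are integers $0\le\rho_i\le R$ such that
\[
\ell_r(i)=\ell'_r(i)\iff r\le\rho_i.
\]
If $\rho_i\ge1$, then $\sigma(i)=\sigma'(i)$. Moreover,
\begin{equation}\label{eq:lipschitz}
\rho_i-\rho_j>s\ge1\quad\Longrightarrow\quad T_{ij}<\Lambda^{-s}.
\end{equation}
Indeed, otherwise $\ell_{\rho_i-s}(j)$ appears in $\ell_{\rho_i}(i)=\ell'_{\rho_i}(i)$. A label contains its level and its coordinate, so $\ell_{\rho_i-s}(j)=\ell'_{\rho_i-s}(j)$, which means that $\rho_j\ge\rho_i-s$.

\subsection{The comparison inequality}
The next proposition is the heart of the proof. It pairs a point of $K$ with a nonnegative function on $K'$, counting each coordinate once for every label the two bodies share. The trivial lower bound is $-40R\,\nu(f')$, and we replace the factor $R$ by a sum of about $\log R$ terms.

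\begin{proposition}\label{prop:compare}
For every $x\in K$ and $f'\in\cA_{K'}$,
\[
w\sum_{i=1}^N\rho_i\,\langle\nabla g_i,x\rangle\,y_i'(f')\ \ge\ -Cd\sum_{\tau\in\cT}\big(f'(0)+f'(\zeta'_\tau)\big).
\]
\end{proposition}

Fix $x\in K$ for the rest of the section. Put $\bar a_i=w\langle\nabla g_i,x\rangle$, and let $a$ be obtained from $\bar a$ by replacing the entries of absolute value less than $\delta$ by zero. By \eqref{eq:l1}, the vector $a$ has at most $20/\delta$ nonzero entries, $\|a\|_1\le20$, and $|\bar a-a|^2\le20\delta$. Define linear forms on $\R^N$ by
\[
U_r(y)=\sum_{i:\,\rho_i>r}a_iy_i\quad(0\le r\le R),\qquad\text{so that}\qquad\sum_i\rho_ia_iy_i=\sum_{r=0}^{R-1}U_r(y).
\]
We first study these forms under the Poisson processes of $K$. We will then pass to $K'$ by means of the records.

Fix $\tau\in\cT$. For $f\in Y_\tau$, abbreviate
\[
X=f(x)\ge0,\qquad U_r=U_r(y(f)),\qquad D_r=X-U_r,\qquad\xi_r=(D_r)_--(U_r)_-.
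\]
Thus $\xi_r$ is the signed distance of $U_r$ from the interval $[0,X]$. Checking the three possible sign patterns of $(U_r,D_r)$ gives
\begin{equation}\label{eq:xi}
\begin{gathered}
|\xi_r|\le\min(|U_r|,|D_r|),\\
0\le U_r-\xi_r\le\min(X,|U_r|),\qquad0\le D_r+\xi_r\le\min(X,|D_r|).
\end{gathered}
\end{equation}
Let $\bar\xi_r$ be the point of $[-1,1]$ closest to $\xi_r$, so that $|\xi_r-\bar\xi_r|\le\xi_r^2$.

Call a level $0\le r<R$ \emph{light} if $\sum_{\rho_i=r+1}|a_i|\le1/(30\tau)$. At most $600\tau$ levels are not light. Call $f$ \emph{wide} if $|\xi_r|>1/R$ for at least two levels $r$. In that case, let $s(f)$ be the difference between the largest and the smallest such level.

\begin{lemma}\label{lem:moments}
With all integrals taken with respect to $p_\tau$:
\begin{enumerate}
\item $|\int\bar\xi_r\bar\xi_{r'}|\le R^{-2}$ whenever $0\le r<r'\le R$;
\item $\int\bar\xi_r^{\,2}\le1/100$ for every light level $r$;
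\item $\int_{\{f\text{ wide}\}}e^{s(f)+2}\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $f(x)=f(0)+\langle\hat f,\Phi x\rangle$, we have $D_r=\sum_{\rho_i\le r}a_iy_i+\beta$, where
\[
\beta=f(0)+\big\langle\hat f,\big(w^{-1/2}(\bar a-a),\,\delta Qx\big)\big\rangle.
\]
By \eqref{eq:mean}, $\int f(0)^2\le2\tau/d$. Using \eqref{eq:hat} for the second term, we get $\int\beta^2\le n^{-1/25}$.

Let $r<r'$, and write $s=r'-r$, $D=D_r$ and $U=U_{r'}$. By \eqref{eq:y}, $|U|\le40R$ and $\int(D^2+U^2)\le CR^2$. If $\rho_i>r'$ and $\rho_j\le r$, then $T_{ij}<\Lambda^{-s}$ by \eqref{eq:lipschitz}. Since $\|a\|_1\le20$, convexity yields
\begin{equation}\label{eq:decay}
\int D^2U^2\le C\Lambda^{-s},\qquad\Big|\int DU\Big|\le C\Lambda^{-s/2}.
\end{equation}
Here the terms involving $\beta$ have been absorbed, using $\Lambda^{-s}\ge n^{-1/100}$.

(1) Write $\bar\xi_r\bar\xi_{r'}+DU=(\bar\xi_r+D)\bar\xi_{r'}+D(U-\bar\xi_{r'})$. By \eqref{eq:xi},
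\[
|\bar\xi_r\bar\xi_{r'}+DU|\le|U|\big(\sqrt{X|D|}+D^2\big)+|D|\big(\sqrt{X|U|}+U^2\big).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:decay}, both $\int|U|D^2$ and $\int|D|U^2$ are at most $CR\Lambda^{-1/2}$. Since $\int X\le2$, a second application of Cauchy--Schwarz bounds the integrals of the other two terms by $CR^{1/2}\Lambda^{-1/4}$. As $\Lambda\ge R^{12}$, the claim follows.

(2) For fixed $X$, the number $\bar\xi_r$ is a $1$-Lipschitz function of $U_r$. Therefore
\[
\bar\xi_r^{\,2}\le2\bar\xi_r\bar\xi_{r+1}+(U_r-U_{r+1})^2.
\]
By (1) and \eqref{eq:y}, the right-hand side has integral at most $2R^{-2}+4/900$.

(3) If $s(f)=s$, then $|D_r|>1/R$ and $|U_{r+s}|>1/R$ for some $r$. By \eqref{eq:decay}, the set of such $f$ has measure at most $CR^5\Lambda^{-s}$. Now sum over $s\ge1$.
\end{proof}

The lemma says that the levels behave almost independently. Consequently, it is exponentially unlikely that many of the forms $U_r$ fall below their usual values simultaneously. Let $I$ be a set of $m\ge1$ light levels, put $u_r=\int\bar\xi_r\,dp_\tau$, and consider the tests
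\[
E(t)=\{y\in\R^N:U_r(y)\le u_r+t\text{ for at least $m/2$ levels }r\in I\}.
\]

\begin{lemma}\label{lem:tails}
We have
\[
\PP\big(y(S_\tau)\in E(22)\big)\ge\tfrac34,\qquad\PP\big(y(S_\tau)\in E(-22)\big)\le25e^{-m/5}.
\]
\end{lemma}

\begin{proof}
Write $S_\tau=G+\sum_bf_b$ and $W_r=\sum_b\bar\xi_r(f_b)-u_r$. Say that $r\in I$ is \emph{hit} if $|\xi_r(f_b)|>1$ for some $b$. By \eqref{eq:y}, outside an event of probability $CRn^{-2}\le e^{-R}$ we have $|U_r(y(G))|\le1$ for all $r$. In that case \eqref{eq:xi} shows that every level which is not hit satisfies
\begin{equation}\label{eq:sandwich}
W_r-1\le U_r(y(S_\tau))-u_r\le W_r+1+\sum_bf_b(x).
\end{equation}

By (F1) and Lemma \ref{lem:moments}(2), the expected number of $r\in I$ which are hit or have $|W_r|>1$ is at most $m/50$. This number therefore exceeds $m/2$ with probability at most $1/25$. By \eqref{eq:mean}, $\sum_bf_b(x)$ exceeds $20$ with probability at most $1/10$. The first assertion follows from \eqref{eq:sandwich}.

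For the second, let $\varphi(f)$ be the number of $r\in I$ with $|\xi_r(f)|>1$. It is at most $s(f)+1$ if $f$ is wide, and at most $1$ otherwise. By Lemma \ref{lem:moments}, $\int(e^\varphi-1)\,dp_\tau\le m/50+1$. So by (F1), the probability that $m/4$ or more levels are hit is at most $e^{1-m/5}$.

Next fix $I'\subset I$ and let $\psi=\sum_{r\in I'}\bar\xi_r$. We have $|\psi|\le s(f)+2$ if $f$ is wide, and $|\psi|\le2$ otherwise. Thus
\[
\log\E\exp\Big(-\sum_{r\in I'}W_r\Big)=\int(e^{-\psi}-1+\psi)\,dp_\tau\le2\int\psi^2dp_\tau+1\le\frac m{50}+3.
\]
Suppose that $y(S_\tau)\in E(-22)$, that fewer than $m/4$ levels are hit, and that \eqref{eq:sandwich} holds. Then $\sum_{r\in I'}W_r\le-21m/4$ for some $I'\subset I$. Altogether,
\[
\PP\big(y(S_\tau)\in E(-22)\big)\le e^{-R}+e^{1-m/5}+2^me^{3+m/50-21m/4}\le25e^{-m/5}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare}]
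By homogeneity, assume $\nu(f')=1$. Put $t_r=U_r(y'(f'))$, so that $|t_r|\le40$. We claim that for each $\tau\in\cT$,
\begin{equation}\label{eq:weak}
\#\{0\le r<R:t_r\le-46/\tau\}\le C\tau\big(1+d\,f'(\zeta'_\tau)\big).
\end{equation}
Let $I$ consist of the light levels in this set. It suffices to bound $m=|I|$, and we may assume $m\ge1$.

The forms $U_r$ involve only coordinates with $\rho_i\ge1$, and on these the records of $K$ and $K'$ agree. Since $\|a\|_1\le20$, it follows that $|U_r(Y^{\tau,l})-U_r(Y'^{\,\tau,l})|\le1$ for all $r$ and $l$. Applying \eqref{eq:sample} to both bodies, we deduce from Lemma \ref{lem:tails} that
\[
\PP\big(y'(S'_\tau)\in E(23)\big)\ge\tfrac12,\qquad\PP\big(y'(S'_\tau)\in E(-23)\big)\le27e^{-m/5}.
\]
By the choice of $I$, translation by $\tau y'(f')$ maps $E(23)$ into $E(-23)$. Hence $y'(S'_\tau+\tau f')\in E(-23)$ with probability at least $\frac12$. Now (F2), together with \eqref{eq:shift} for $K'$, gives
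\[
\frac m{10}-C\le\KL(S'_\tau+\tau f'\,\|\,S'_\tau)\le\tau d\,f'(\zeta'_\tau)+1,
\]
which proves \eqref{eq:weak}.

If $(t_r)_-\ge92/R$, then $46/\tau\le(t_r)_-<92/\tau$ for some $\tau\in\cT$. So by \eqref{eq:weak},
\[
\sum_i\rho_ia_iy_i'(f')=\sum_{r<R}t_r\ge-92-C\sum_{\tau\in\cT}\big(1+d\,f'(\zeta'_\tau)\big).
\]
Replacing $a$ by $\bar a$ changes the left-hand side by at most $R\,|\bar a-a|\,|y'(f')|\le1$. Since $d\,f'(0)=1$, the proof is complete.
\end{proof}

\section{The universal position}\label{sec:position}

\subsection{Realizing the labels in $\R^n$}
Let $\mathcal H=\R^{\cL}\oplus\R^n$, and let $(e_\ell)_{\ell\in\cL}$ be the standard basis of the first summand. Each body will be placed in an $n$-dimensional subspace of $\mathcal H$ and then mapped to $\R^n$ by a Gaussian matrix. No single matrix is well behaved on every subspace, so we prepare many matrices and let each body choose one.

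\begin{lemma}\label{lem:matrices}
There are linear maps $J_1,\ldots,J_M:\mathcal H\to\R^n$, each of norm at most $3$ on the summand $\R^n$, with the following property. For every linear isometry $\iota:\R^n\to\mathcal H$ and every set $Z\subset B_2^n$ of at most $n^2$ points, there are $\alpha\le M$, $B\in GL_n$, $\kappa_1\in[0,1]$ and $\kappa_2\in[0,16/\eta]$ such that:
\begin{enumerate}
\item $\|B-J_\alpha\iota\|\le2\eta$;
\item $|\langle B^{-T}z,B^{-T}z'\rangle-\kappa_2\langle z,z'\rangle|\le n^{-1/5}$ for all $z,z'\in Z$;
\item $|\langle B^{-T}z,J_\beta e_\ell\rangle-\kappa_1\mathbf 1_{\alpha=\beta}\langle\iota z,e_\ell\rangle|\le n^{-1/5}$ for all $z\in Z$, $\ell\in\cL$ and $\beta\le M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=\lceil\exp(n^{1/5})\rceil$, and let the $J_\alpha$ have independent $N(0,1/n)$ entries. Put $D=\dim\mathcal H$, so that $n\le D\le2\exp(n^{1/6})$. By (F6), with probability at least $\frac12$ all the $J_\alpha$ have norm at most $3$ on $\R^n$ and all their columns have norm at most $2$. In that case $\|J_\alpha\|\le2\sqrt D$.

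Regard $Z$ as a list of $n^2$ points. The pairs $(\iota,Z)$ have a $D^{-2}$-net of cardinality at most $(CD^3)^{nD+n^3}\le e^{M/16}$. It is enough to prove (1)--(3) on this net, with halved right-hand sides and with $\|B^{-1}\|\le1/\eta$, since the same $\alpha,B,\kappa_1,\kappa_2$ then serve all nearby pairs. So fix $(\iota,Z)$ in the net.

Take a singular value decomposition $J_\alpha\iota=O_1\Sigma O_2$, in which $O_2$ is Haar distributed and independent of $\Sigma$. Set
\[
B_\alpha=O_1(\Sigma+\eta)O_2,\qquad\kappa_1=\tfrac1n\Tr\Sigma(\Sigma+\eta)^{-1},\qquad\kappa_2=\tfrac1n\Tr(\Sigma+\eta)^{-2}.
\]
Then $\|B_\alpha-J_\alpha\iota\|=\eta$ and $\|B_\alpha^{-1}\|\le1/\eta$. Deleting $k=\lceil\eta n\rceil$ columns, we get from interlacing and (F6) that
\[
\E\kappa_2\le\frac k{n\eta^2}+\frac{n-k}{k-1}\le\frac4\eta.
\]
Furthermore, $B_\alpha^{-1}B_\alpha^{-T}=O_2^T(\Sigma+\eta)^{-2}O_2$, and
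\[
\langle B_\alpha^{-T}z,J_\alpha e_\ell\rangle=\langle\Sigma(\Sigma+\eta)^{-1}O_2z,\,O_2\iota^Te_\ell\rangle+\langle B_\alpha^{-T}z,\,J_\alpha(I-\iota\iota^T)e_\ell\rangle.
\]
Conditionally on $J_\alpha\iota$, the last term is a centered Gaussian of variance at most $1/(\eta^2n)$. Call $\alpha$ \emph{good} if $\kappa_2\le16/\eta$ and the halved forms of (2), and of (3) for $\beta=\alpha$, hold. By Markov's inequality, (F5) and a union bound, each $\alpha$ is good with probability at least $\frac12$, independently of the others. So, except with probability $e^{-M/8}$, at least $M/4$ indices are good.

Say that $\alpha\ne\beta$ are \emph{in conflict} if
\[
|\langle B_\alpha^{-T}z,J_\beta e_\ell\rangle|>\eta^{-1}n^{-1/4}|J_\beta e_\ell|
\]
for some $z\in Z$ and $\ell\in\cL$, or if this holds with $\alpha,\beta$ exchanged. It remains to find a good index which is in conflict with no other.

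Multiplying each $J_\alpha$ on the left by an independent Haar matrix $V_\alpha$ preserves the joint law, and replaces $B_\alpha$ by $V_\alpha B_\alpha$. Given the original matrices, a conflict between $\alpha$ and $\beta$ depends only on $V_\alpha^TV_\beta$. By (F5), its probability is at most $q=Cn^2|\cL|e^{-c\sqrt n}$. The matrices $V_\alpha^TV_\beta$ attached to the edges of a forest are independent. If $M/4$ indices take part in conflicts, then the conflict graph contains a forest with $\lceil M/8\rceil$ edges, and this has probability at most $(M^2q)^{\lceil M/8\rceil}\le e^{-M/8}$.

Each point of the net thus fails with probability at most $2e^{-M/8}$, and a union bound finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:position}}
It suffices to treat bodies in John position. For such a body $K$, define an isometry $\Psi:\R^N\oplus\R^n\to\mathcal H$ which is the identity on $\R^n$ and satisfies
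\[
\Psi e_i=R^{-1/2}\sum_{r=1}^Re_{\ell_r(i)}\qquad(i\le N).
\]
For two bodies $K,K'$ and $i,j\le N$, we have $\langle\Psi e_i,\Psi'e_j\rangle=\mathbf 1_{i=j}\,\rho_i/R$.

Let $\iota$ be an isometry of $\R^n$ onto the image of $\Psi\Phi$, and let $Z=\{\iota^T(0,v_j)\}$, with $v_j$ as in \eqref{eq:lowner}. Take $\alpha,B,\kappa_1,\kappa_2$ from Lemma \ref{lem:matrices}, and define
\[
A=B\iota^T\Psi\Phi\in GL_n,\qquad\widetilde K=AK.
\]

We first describe the points of $\widetilde K$. For $x\in K$, let $\Phi_0x$ be the component of $\Phi x$ in $\R^N$. By Lemma \ref{lem:matrices}(1) and \eqref{eq:l1},
\begin{equation}\label{eq:points}
|Ax-J_\alpha\Psi\Phi_0x|\le10\eta+6\delta\le11\eta,\qquad\|\Psi\Phi_0x\|_1\le20\sqrt{R/w}.
\end{equation}

Next we describe the functionals. For $f\in\cA_K$, write $A^{-T}\nabla f=B^{-T}z_f$. The vector $z_f$ is determined by the identity $\langle z_f,\iota^T\Psi\Phi x\rangle=\langle\nabla f,x\rangle$. Therefore
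\[
\iota z_f=\Psi\hat f,\qquad z_f=\delta^{-1}\iota^T(0,Q^{-T}\nabla f)\in\delta^{-1}nf(o)\conv Z,
\]
where we used \eqref{eq:lowner}. Put $\omega(f)=d\,(f(0)+f(o))$. By Lemma \ref{lem:matrices}(2) and \eqref{eq:hat},
\begin{equation}\label{eq:functionals}
|A^{-T}\nabla f|^2\le\kappa_2|\hat f|^2+n^{-1/5}\delta^{-2}\omega(f)^2\le CR^2\omega(f)^2.
\end{equation}

Now take two bodies $K,K'$, a point $x\in K$ and a function $f'\in\cA_{K'}$. By \eqref{eq:points} and \eqref{eq:functionals}, and since $\eta=R^{-2}$,
\[
\langle A'^{-T}\nabla f',Ax\rangle\ge\langle B'^{-T}z'_{f'},\,J_\alpha\Psi\Phi_0x\rangle-C\omega'(f')/R.
\]
Apply Lemma \ref{lem:matrices}(3) for $K'$ to the inner product on the right. Up to an error of at most $20\sqrt{R/w}\,\delta^{-1}n^{-1/5}\omega'(f')\le\omega'(f')/R$, it equals
\[
\kappa_1'\mathbf 1_{\alpha=\alpha'}\langle\Psi'\hat f',\Psi\Phi_0x\rangle=\frac{\kappa_1'\mathbf 1_{\alpha=\alpha'}}R\sqrt{\frac{w'}w}\cdot w\sum_i\rho_i\langle\nabla g_i,x\rangle\,y_i'(f').
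\]
Here $0\le\kappa_1'\le1$ and $w'/w\le10$. So Proposition \ref{prop:compare} gives
\[
\langle\nabla f',A'^{-1}Ax\rangle\ge-\frac{Cd}R\Big(f'(o')+\sum_{\tau\in\cT}\big(f'(0)+f'(\zeta'_\tau)\big)\Big)=-\lambda f'(z'),
\]
where $z'\in K'$ is the average of the $2|\cT|+1$ points at which $f'$ is evaluated, and
\[
\lambda=\frac{Cd\,(2|\cT|+1)}R\le C'\,\frac{n(\log\log n)^2}{\log n}.
\]
In other words, $f'(z'+\lambda^{-1}A'^{-1}Ax)\ge0$ for every $f'\in\cA_{K'}$, so this point belongs to $K'$. Hence $AK\subset\lambda(A'K'-A'z')$. The point $z_{K'}=A'z'$ depends only on $K'$, and the theorem is proved.\qed

\subsection{Further remarks on the radius}
Our argument does not close the gap of $(\log\log n)^2$ in Theorem \ref{thm:radius}. One factor $\log\log n$ comes from taking $\Lambda$ to be a power of $\log n$, which limits the number of levels. The other comes from summing the weak-type estimate \eqref{eq:weak} over the dyadic scales $\tau$. We know of no example in which either loss is necessary, and propose the following.

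\begin{conjecture}
There is an absolute constant $C$ such that $\rad_n\le Cn/\log n$ for all $n\ge2$.
\end{conjecture}

The reference body we construct is far from explicit, and it cannot be centrally symmetric. It would be interesting to find an explicit body whose distance to every convex body is $o(n)$.

\end{document}
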